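# A characterization of the multi-parameter dilations that admit the Fefferman–Stein area theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine for which multi-parameter dilation groups maximal functions control area integrals in the Hardy space range. Consider an $r$-parameter group of diagonal automorphisms, containing a contraction, of a simply connected nilpotent Lie group $G$; the case $G=\mathbb R^d$ is included. For $0<p\le1$, the estimate
$$\|S_\psi f\|_p\lesssim\|M_\phi f\|_p$$
holds for every $L^2$-bounded area integral $S_\psi$ if and only if the induced dilations of $G/[G,G]$ form a product of $r$ one-parameter groups. In that case finitely many area integrals also control the maximal function. For the Zygmund dilations, the estimate fails on $\mathbb R^3$ for every nonzero kernel but holds on the Heisenberg group. As an application, the area integral and the nontangential maximal function of a Poisson integral have comparable $L^1$ norms on every Riemannian symmetric space of noncompact type.

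## 1. Introduction

Real-variable Hardy space theory rests on the fact that a maximal function, whose kernel has no cancellation, has the same $L^p$ size as an area integral even when $p\le1$. With one parameter this is due to Fefferman–Stein [FS]; see [FoS] for homogeneous groups. The product theorem is due to Gundy–Stein [GS]; see also Malliavin–Malliavin [MM], Brossard [Br] and Merryfield [Me]. Later versions treat flags [HLLW], products of stratified groups [CFLY] and twisted products [LLWW].

The simplest dilation group that is not a product is the Zygmund group. Its singular integrals were studied by Ricci–Stein [RS2] and Fefferman–Pipher [FP], and its Hardy spaces have been defined through square functions [HL]. Martikainen [M1] recently found that Zygmund and bi-parameter rectangles satisfy the same sharp Journé lemma, and then proved Zygmund's conjecture [M2]. Journé's lemma is a basic tool of product Hardy space theory, so one may ask whether the comparison underlying that theory also extends.

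It does not, and the layered rectangles of [M1] are the obstruction. On the Heisenberg group, with the same dilations, these layers become almost orthogonal and the comparison is true. Both facts are cases of a general classification.

The classification bears on an older problem. Korányi–Putz [KP] proved area theorems for symmetric spaces of rank one and their products. In general rank, Sjögren [Sj] proved admissible convergence of Poisson integrals for $p>1$; see [ST] for Littlewood–Paley theory on triangle buildings in the same range. We know of no earlier $L^1$ area theorem for an irreducible space of higher rank.

### The setting and the characterization

Let $G$ be a connected, simply connected nilpotent Lie group, identified with its Lie algebra $\mathfrak g$ by the exponential map. A *dilation group* is a family of automorphisms
$$\delta_tX_a=e^{\lambda_a(t)}X_a,\qquad t\in\mathbb R^r.$$
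Here $(X_a)$ is a basis of $\mathfrak g$, the linear forms $\lambda_a$ span the dual of $\mathbb R^r$, and some $v\in\mathbb R^r$ satisfies $\lambda_a(v)>0$ for all $a$. Choose the basis so that the vectors $X_a$, $a>d$, span $[\mathfrak g,\mathfrak g]$. Then $X_1,\dots,X_d$ generate $\mathfrak g$, and we call them the *generators*. The dilation group is of *product type* if their weights $\lambda_1,\dots,\lambda_d$ lie on exactly $r$ rays.

Let $B$ be the unit ball in these coordinates. For $\phi,\psi\in C_c^\infty(G)$ put
$$A_t^\phi f(x)=\int f(x\,\delta_ty)\phi(y)\,dy,\qquad M_\phi f=\sup_{t\in\mathbb R^r}|A_t^\phi f|,$$
$$S_\psi f(x)=\Big(\int_{\mathbb R^r}\int_B|A_t^\psi f(x\,\delta_ty)|^2\,dy\,dt\Big)^{1/2}.$$
Call $\psi$ *admissible* if $S_\psi$ is bounded on $L^2(G)$.

**Theorem 1.1 (Characterization of the area theorem).** *Let $0<p\le1$ and $\int\phi=1$. The estimate*
$$\|S_\psi f\|_p\lesssim\|M_\phi f\|_p,\qquad f\in L^2(G),\tag{1.1}$$
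*holds for every admissible $\psi$ if and only if the dilation group is of product type. In that case there are finitely many admissible kernels $\psi_l$ such that*
$$\|M_\phi f\|_p\sim\sum_l\|S_{\psi_l}f\|_p,\qquad f\in L^2(G),\tag{1.2}$$
*and both estimates hold for $0<p<2$.*

### Consequences for the Zygmund dilations

**Corollary 1.2.** *Let $\delta_tx=(e^{t_1}x_1,e^{t_2}x_2,e^{t_1+t_2}x_3)$ and $0<p\le1$. On the abelian group $\mathbb R^3$, (1.1) fails for every nonzero $\psi\in C_c^\infty$. On the Heisenberg group, where $[X_1,X_2]=X_3$, (1.1) holds for every admissible $\psi$, and (1.2) holds.*

The claim about every nonzero kernel is proved in Section 3. It shows that no area integral of this form describes the maximal Hardy space of the Zygmund dilations on $\mathbb R^3$.

### Harmonic functions in higher rank

Let $\mathbf G/\mathbf K$ be a Riemannian symmetric space of noncompact type and rank $r$, with base point $o$ and Iwasawa decomposition $\mathbf G=\overline{\mathbf N}\mathbf A\mathbf K$. Take $G=\overline{\mathbf N}$. Let $\delta_t$ be conjugation by the element $a_t\in\mathbf A$ that multiplies the $i$th simple root space of $\mathfrak g$ by $e^{t_i}$. These root spaces generate $\mathfrak g$, so the dilation group is of product type.

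If $P$ is the Poisson kernel, the Poisson integral of $f$ at the point $xa_t\cdot o$ is $u(x,t)=A_t^Pf(x)$. A word $W$ in the generators is a left-invariant differential operator on $\overline{\mathbf N}\mathbf A$. Write $u_W$ for the corresponding derivative of $u$, and define
$$\mathcal Nu(x)=\sup_{t,\ y\in B}|u(x\delta_ty,t)|,\qquad \mathcal Au(x)^2=\sum_W\int_{\mathbb R^r}\int_B|u_W(x\delta_ty,t)|^2\,dy\,dt.$$
The sum runs over the words of length at most $\ell$ in which every simple root occurs.

**Theorem 1.3 (The $H^1$ area theorem in every rank).** *For every sufficiently large $\ell$ and all $f\in L^2(G)$,*
$$\|\mathcal Nu\|_1\sim\|\mathcal Au\|_1\sim\|M_\phi f\|_1 .$$

We do not treat Poisson integrals for $p<1$.

### How the characterization is proved

For necessity we superpose many oscillating layers and multiply by concentrated functions of the remaining variables. A rectangle that sees many layers at once must be thin in one of those variables, whereas the area integral collects all layers at every thickness.

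For sufficiency we remove one cancellation at a time. Section 2 gives a one-parameter inequality in the tradition of [Br, Me], valid for arbitrary kernels. Averages in different parameters need not commute, but Lemma 4.1 splits a kernel into pieces for which some parameter can be removed first. The resulting error is estimated by induction in Section 5. The converse uses a maximal inequality for truncated sums in place of an atomic decomposition.

### Notation and conventions

Write $\phi_t$ for the image of the measure $\phi\,dy$ under $\delta_t$, and $[y]$ for the unit mass at $y$. The notation $A_t^\phi$ extends to compactly supported distributions, and $A^\phi=A^\phi_0$. Thus $A_t^\phi=A^{\phi_t}$ and $A^\phi A^\psi=A^{\phi*\psi}$. We identify the enveloping algebra $\mathcal U(\mathfrak g)$ with the distributions supported at the identity.

Let $\mathcal B_N(K)$ be the set of smooth functions supported in the compact set $K$ with $C^N$ norm at most one. For a fixed large $N_0$, put
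$$\mathcal Mf=\sup_{\phi\in\mathcal B_{N_0}(B)}M_\phi f.$$
Dilating along $v$ shows that $|A_t^\phi f(x\delta_ty)|\lesssim_K\mathcal Mf(x)$ for $\phi\in\mathcal B_{N_0}(K)$ and $y\in K$.

The strong maximal function $Mf=\sup_tA_t^{1_B}|f|$ is bounded on $L^2$. Indeed, in coordinates of the second kind it is dominated by a composition of maximal functions along one-parameter subgroups. Implicit constants may depend on the dilation group, on $p$ and on the fixed kernels.

## 2. One-parameter tools for area estimates

The first subsection shows how to exchange kernels. The second proves the inequality that drives the induction. Throughout, $H$ is a group as above with one-parameter dilations $\delta_k$ whose weights are positive.

### 2.1. Changing the kernel

**Lemma 2.1 (A local reproducing formula).** *Let $\phi\in C_c^\infty(H)$ have integral one. For smooth $\psi$ supported in $K$, put $\psi^0=\psi$ and $\psi^{m+1}=\psi^m-\psi^m*\phi_{-m}$. Then*
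$$\psi=\sum_{m<n}\psi^m*\phi_{-m}+\psi^n.$$
*All $\psi^m$ are supported in one ball $K'$. For all $N$ and $\beta$ there is $N_1$ such that $\|\psi^m\|_{C^N}\lesssim e^{-\beta m}\|\psi\|_{C^{N_1}}$.*

*Proof.* The identity telescopes, and the supports of $\phi_{-m}$ shrink geometrically. Measure smoothness by right-invariant derivatives, which commute with convolution on the right. Each step multiplies such a norm by at most $C_0=1+\|\phi\|_1$. Alternatively, by the mean value theorem, step $m$ gains a factor $Ce^{-cm}$ at the cost of one derivative. Using the second estimate in the last $j$ steps gives
$$\|\psi^m\|_{C^N}\lesssim_j C_0^me^{-cjm}\|\psi\|_{C^{N+j}}.$$
Take $j$ large. ∎

The next proof uses the standard absorption argument; compare [Ry].

**Lemma 2.2 (One kernel controls all kernels).** *Suppose $v\in\mathbb Z^r$ and $\int\phi=1$, and put $M_\phi^\circ f=\sup_{t\in\mathbb Z^r}|A_t^\phi f|$. If $0<p<2$ and $N_0$ is large, then $\|\mathcal Mf\|_p\lesssim\|M_\phi^\circ f\|_p$ for $f\in L^2(G)$.*

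*Proof.* Let $q=p/2$, $e^Q=\det\delta_v$, and
$$T(x)=\sup\{e^{-Qj/q}|A_t^\phi f(x\delta_ty)|:\ t\in\mathbb Z^r,\ j\ge0,\ y\in\delta_{jv}B\}.$$
Then $T\lesssim Mf<\infty$ almost everywhere. For $\psi\in\mathcal B_{N_0}(K)$ and $t,j,y$ as above, Lemma 2.1 along $v$ gives
$$|A_t^\psi f(x\delta_ty)|\lesssim\sum_{m\ge0}e^{-\beta m}\big(e^{Q(j+m)/q}T(x)\big)^{1-q}e^{Qj}M\big((M^\circ_\phi f)^q\big)(x).$$
Take $\beta$ large. The choice $\psi=\phi$ yields $T^q\lesssim M((M_\phi^\circ f)^q)$. General $\psi$ and $j=0$ then give the same bound for $(\mathcal Mf)^q$. Now use the $L^2$ bound for $M$. ∎

**Remark 2.3 (Suprema over kernels).** Let $V$ be a linear space of smooth functions supported in $K$, and fix $N$. For large $N_1$, an orthonormal basis $(\eta_m)\subset V$ for the Sobolev inner product of order $N_1$ satisfies $\sum\|\eta_m\|_{C^N}^2<\infty$. This is because Sobolev embeddings on a ball with a large loss of derivatives are Hilbert–Schmidt. Also,
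$$\sup_{\psi\in V\cap\mathcal B_{N_1}(K)}|A_t^\psi f|^2\lesssim\sum_m|A_t^{\eta_m}f|^2 .$$
Hence each quadratic estimate below with constant $C\|\psi\|_{C^N}^2$ also holds with this pointwise supremum.

### 2.2. From a martingale identity to a localized estimate

Fix a probability density $\mu\in C_c^\infty(H)$ with $\mu(0)>0$, and put
$$\varphi=\mu*\mu_{-1}*\mu_{-2}*\cdots.$$
This is a smooth, compactly supported probability density with $\varphi(0)>0$ and $\varphi=\mu*\varphi_{-1}$. By dilating $\mu$, we can make $\varphi$ positive on any prescribed compact set.

**Lemma 2.4 (Localized area estimate).** *For every compact $K\subset H$ there is a compact $K_1$ such that the following holds for all $N$ and $\epsilon>0$, with a suitable $N_1$. For $F\in L^2(H)$ and $0\le g\le1$, put $U_k=A_k^\varphi F$, $V_k=A_k^\varphi g$, and*
$$F_k^*=\sup_{\eta\in\mathcal B_N(K_1)}|A_k^\eta F|,\qquad \sigma_k=\sup_{\eta\in\mathcal B_N(K_1),\ \int\eta=0}|A_k^\eta g|.$$
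*If $\psi\in\mathcal B_{N_1}(K)$ has integral zero, then*
$$\sum_{k\in\mathbb Z}\int_{V_k\le\epsilon}|A_k^\psi F|^2\lesssim\liminf_{k\to-\infty}\int_{V_k\le3\epsilon}|U_k|^2+\sum_{k\in\mathbb Z}\int_{V_k\le3\epsilon}(F_k^*\sigma_k)^2.\tag{2.1}$$

*Proof.* We may take $F$ real. Choose a smooth $0\le\chi\le1$ that equals $1$ on $(-\infty,2\epsilon]$ and $0$ on $[3\epsilon,\infty)$.

Fix $x$ and $k$, and let $\mathbb E$ denote integration against $\mu(y)\,dy$. Write $U=U_k(x)$ and $U'=U_{k-1}(x\delta_ky)$, and define $V,V'$ likewise. The increments $a=U'-U$ and $b=V'-V$ have mean zero. Therefore
$$\mathbb E[U'^2\chi^2(V')]-U^2\chi^2(V)=\mathbb E[a^2\chi^2(V')]+\mathbb E\big[(2Ua+U^2)(\chi^2(V')-\chi^2(V))\big].$$
Call the first term on the right $\Gamma_k(x)$. In the term containing $U^2$, use Taylor's formula and $\mathbb Eb=0$. In the term containing $Ua$, use
$$|\chi^2(V')-\chi^2(V)|\lesssim|b|\chi(V')+b^2.$$
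The right side is then at least
$$\tfrac12\Gamma_k(x)-C\,\mathbb E\big[(U^2+U'^2)\,b^2\,1_{\min(V,V')\le3\epsilon}\big].$$
For large $K_1$, the quantity $(|U|+|U'|)|b|$ is bounded by a multiple of $F_k^*\sigma_k$ at $x$, and also by a multiple of $F_{k-1}^*\sigma_{k-1}$ at $x\delta_ky$. Integrating in $x$ and telescoping, we find that $\sum_k\int\Gamma_k$ is bounded by the right side of (2.1).

It remains to pass from $\Gamma_k$ to $\psi$. Choose a smooth $\theta$ of integral one with compact support in $\{\mu>0\}$. Apply Lemma 2.1 with $\phi=\theta*\varphi_{-1}$; all the $\psi^m$ have integral zero. For $X\in\mathfrak h$, the kernel $X*\theta$ has integral zero and is $O(\mu)$. Hence
$$|A_j^{X*\phi}F(z)|^2\lesssim\Gamma_j(z)\quad\text{if }V_{j-1}\le2\epsilon\text{ on }z\,\delta_j(\operatorname{supp}\mu).\tag{2.2}$$

Suppose $V_k(x)\le\epsilon$. For $m\ge0$, $w\in K'$ and $y\in\operatorname{supp}\mu$,
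$$|V_{k-m-1}(x\,\delta_kw\,\delta_{k-m}y)-V_k(x)|\le C_1e^{C_1m}\sigma_k(x),$$
because the difference of the two kernels has integral zero. Let $n\in[0,\infty]$ be the first $m$ for which the right side exceeds $\epsilon$. For $m<n$, Poincaré's inequality on $K'$ and (2.2) give
$$|A_k^{\psi^m}A_{k-m}^\phi F(x)|^2\lesssim e^{Cm}\|\psi^m\|_\infty^2\int_{K'}\Gamma_{k-m}(x\delta_kw)\,dw.$$
Taking $\beta$ large in Lemma 2.1, we also have
$$|A_k^{\psi^n}F(x)|\lesssim e^{-C_1n}F_k^*(x)\lesssim F_k^*(x)\sigma_k(x).$$
This remainder is absent if $n=\infty$. Thus
$$|A_k^\psi F(x)|^2\lesssim\sum_{m\ge0}e^{-m}\int_{K'}\Gamma_{k-m}(x\delta_kw)\,dw+(F_k^*\sigma_k)^2(x).$$
Integrate over $\{V_k\le\epsilon\}$ and sum in $k$. ∎

## 3. Failure outside product type

We first construct almost periodic test functions on $G/[G,G]=\mathbb R^d$ and then localize them on $G$. In this section $0<p\le1$, and the dilation group is not of product type.

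Choose one generator weight from each ray. These weights are dependent and pairwise nonproportional, so a minimal dependence has at least three terms. Two of its coefficients have the same sign. After relabelling and completing to a basis, we obtain
$$b_1\lambda_1+b_2\lambda_2=\sum_{j\in Z}c_j\lambda_j,\qquad b_1,b_2>0,\tag{3.1}$$
where $Z\subset\{3,\dots,d\}$ and $\{\lambda_2\}\cup\{\lambda_j\}_{j\in Z}$ is a basis. Evaluating at $v$ shows that $Z_+=\{j:c_j>0\}$ is nonempty. Put $z=\#Z_+$.

Let $\bar\psi$ be the integral of $\psi$ over all coordinates outside $\{1,2\}\cup Z$. We prove that (1.1) fails whenever $\bar\psi\ne0$. For the Zygmund dilations of $\mathbb R^3$ we have $\bar\psi=\psi$, so this gives the first assertion of Corollary 1.2.

In general there is an admissible $\psi$ with $\bar\psi\ne0$. Convolve $\phi$ on the right with nonzero smooth, compactly supported densities of integral zero on the $r$ subgroups $\exp(\mathbb RX_j)$, $j\in\{2\}\cup Z$. The Fourier transform of $\bar\psi$ is then a product of nonzero entire functions. Admissibility follows by using the $\lambda_j(t)$ as coordinates and applying the one-dimensional Plancherel theorem $r$ times.

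### 3.1. The layered test functions

Let $\mathcal T$ be the span of the products $\prod_{j\le d}h_j(x_j)$, where each $h_j$ is smooth and periodic with mean zero. Write $\langle\cdot\rangle$ for the mean of an almost periodic function. Let $S_\psi^\Sigma$ be the area integral restricted to $t\in\Sigma$.

**Proposition 3.1 (The layered test functions).** *If $\bar\psi\neq0$, the ratio $\langle(S_\psi^\Sigma F)^p\rangle/\langle(\mathcal MF)^p\rangle$ is unbounded as $F$ ranges over $\mathcal T\setminus\{0\}$ and $\Sigma$ over bounded sets.*

*Proof.* Take the Fourier transform of $\bar\psi$, with kernel $e^{i\xi\cdot y}$, in the variables outside $Z_+$. It is nonzero at some point $(\xi,w)$ with no vanishing coordinate, where $w=(w_j)_{j\in Z_+}$. For large integers $J$ and $L$, put
$$g(x_1,x_2)=\sum_{\substack{1\le m\le J\\0\le m+n\le zL}}\pm\exp\big(i\xi_1e^{m/b_1}x_1+i\xi_2e^{n/b_2}x_2\big),$$
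with independent random signs. Fix a smooth, compactly supported probability density $\theta$, a large $\Pi$ and a small $\epsilon$. For $j\in Z_+$ put
$$h_j(x_j)=\sum_{k\in\mathbb Z}\frac{(-1)^k}{\rho_j}\,\theta\Big(\frac{x_j-k\Pi}{\rho_j}\Big),\qquad\rho_j=\epsilon e^{-L/c_j}.$$
Let $h_j=e^{i\xi_jx_j}$ for $j\in Z\setminus Z_+$. For the remaining $j\ge3$, let $h_j=e^{i\tau x_j}$, where $\tau>0$ is small in terms of $J$ and $L$. Set $F=g\prod_{j\ge3}h_j$.

*The area integral.* Let $l\in\{0,\dots,L\}^{Z_+}$, $1\le m\le J$ and $n=\sum l_j-m$. By (3.1) there is a unique $t=t(m,l)$ with
$$\lambda_1(t)=-m/b_1,\qquad\lambda_2(t)=-n/b_2,\qquad\lambda_j(t)=-l_j/c_j\quad(j\in Z_+),$$
and $\lambda_j(t)=0$ for the other $j\in Z$. Let $\Sigma$ be a union of disjoint balls of a fixed small radius around these points. Put $\omega_l=\prod_{j\in Z_+}e^{l_j/c_j}$.

Let $E_l$ be the periodic set on which, modulo $2\Pi$, every $x_j$ with $j\in Z_+$ is within $\epsilon e^{-l_j/c_j}$ of $-w_je^{-l_j/c_j}$. These sets are disjoint, and $E_l$ has density comparable to $\omega_l^{-1}$.

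Take $x\in E_l$, $t$ near $t(m,l)$ and $y$ near $0$. By the choice of $(\xi,w)$, the $(m,n)$ term of $A_t^\psi F(x\delta_ty)$ has modulus $\gtrsim\omega_l$. Hence the expectation of $(S_\psi^\Sigma F)^2$ is $\gtrsim J\omega_l^2$ on $E_l$. By the Khintchine–Kahane inequality, some choice of signs gives
$$\langle(S_\psi^\Sigma F)^p\rangle\gtrsim J^{p/2}\sum_l\omega_l^{p-1}\gtrsim\begin{cases}J^{1/2}L^z,&p=1,\\J^{p/2},&p<1.\end{cases}\tag{3.2}$$

*The maximal function.* By a Fourier expansion, it suffices to bound uniformly the averages of $F$ against tensor products of $C^1$ bumps.

Suppose first that $e^{\lambda_j(t)}\ge\rho_j$ for all $j\in Z_+$. Integration by parts bounds the average of $g$ by
$$C\sum_{m,n}\min(1,e^{-m/b_1-\lambda_1(t)})\min(1,e^{-n/b_2-\lambda_2(t)})\le C_L\big(1+(-b_1\lambda_1(t)-b_2\lambda_2(t))_+\big).$$
By (3.1), this is at most $C_L(1+\sum_{c_j<0}\lambda_j(t)_+)$. When $c_j<0$, the average of $h_j$ is $O(e^{-\lambda_j(t)_+})$. So the average of $F$ is at most $C_L$, independently of $J$.

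Suppose next that $e^{\lambda_j(t)}<\rho_j$ for some $j\in Z_+$. We bound the factors separately.

- The average of this $h_j$ is $O(\rho_j^{-1})$ and is supported within $C\rho_j$ of $\Pi\mathbb Z$. The $p$th power of this majorant has mean $O(\rho_j^{1-p})$.
- For the other $k\in Z_+$, the averages of $h_k$ are $O\big((\rho_k+\operatorname{dist}(x_k,\Pi\mathbb Z))^{-1}\big)$. The $p$th power has mean $O(L)$ if $p=1$, and $O(1)$ if $p<1$.
- The strong maximal function of $g$ has mean square $\lesssim\langle|g|^2\rangle\lesssim JL$, by the maximal ergodic theorem in each variable.

The remaining factors are bounded. Altogether,
$$\langle(\mathcal MF)^p\rangle\le C_L+C\begin{cases}J^{1/2}L^{z-1/2},&p=1,\\(JL)^{p/2}e^{-cL},&p<1.\end{cases}$$
Compare with (3.2), and let first $J$ and then $L$ tend to infinity. ∎

### 3.2. Completion of the necessity proof

**Lemma 3.2 (Transfer to the group).** *Estimate (1.1) implies $\langle(S_\psi^\Sigma F)^p\rangle\lesssim\langle(\mathcal MF)^p\rangle$, uniformly in $F\in\mathcal T$ and bounded $\Sigma$.*

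*Proof.* Fix a large integer $q$ and take $N_0\ge q$. Each $\operatorname{ad}X$ is locally nilpotent on $\mathcal U(\mathfrak g)$. So, for any $D'$, we have $D'X^n\in X^q\,\mathcal U(\mathfrak g)$ when $n$ is large. Choosing $n_1\ll\dots\ll n_d$, we get a left-invariant operator
$$D=X_1^{n_1}\cdots X_d^{n_d}$$
that can be written as $X_a^qD_a$ for every $a\le d$.

On functions lifted from $\mathbb R^d$, the field $X_a$ acts as $\partial_a$. Hence $F=DF'$ for some $F'\in\mathcal T$. Fix $0\ne\theta\in C_c^\infty(B)$, and put $\theta^R=\theta\circ\delta_{-Rv}$ and $f_R=D(\theta^RF')$. As $R\to\infty$, the difference $f_R-\theta^RF$ tends to zero uniformly, and the functions $D_a(\theta^RF')$ stay uniformly bounded.

Fix $j_0\ge1$. If $\max_{a\le d}\lambda_a(t)\le j_0$, the sets $\delta_tB$ lie in one compact set. For these $t$ we have $A_t^\eta f_R=\theta^RA_t^\eta F+o(1)$, uniformly in $\eta\in\mathcal B_{N_0}(B)$. If the maximum lies in $[j,j+1]$ with $j\ge j_0$, integrate by parts $q$ times in the maximizing direction. This gives
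$$\mathcal Mf_R\le|\theta^R|\,\mathcal MF+o(1)1_{\delta_{(R+C)v}B}+C_F\sum_{j\ge j_0}e^{-qj}1_{\delta_{(R+Cj)v}B},$$
with $C$ independent of $q$.

Raise this to the power $p$, integrate, and divide by $\det\delta_{Rv}$. Let first $R$ and then $j_0$ tend to infinity. For large $q$, the upper limit is at most $\langle(\mathcal MF)^p\rangle\int|\theta|^p$. With the same normalization, $\|S_\psi^\Sigma f_R\|_p^p$ tends to $\langle(S_\psi^\Sigma F)^p\rangle\int|\theta|^p$. Since $M_\phi\lesssim\mathcal M$, the lemma follows. ∎

Proposition 3.1 and Lemma 3.2 prove the necessity in Theorem 1.1. The construction of $f_R$ works for every dilation group. It also shows that there are nonzero $f$ with $\mathcal Mf\in L^p$.

## 4. Cancellation and $L^2$ estimates in product type

We first factor the admissible kernels and then prove the maximal estimates needed in both directions of (1.2).

From now on the dilation group is of product type. Choose coordinates on $\mathbb R^r$ in which the $r$ rays are the positive multiples of $t_1,\dots,t_r$, and take $v=(1,\dots,1)$. A generator has *color* $i$ if its weight lies on the $i$th ray. Every weight has nonnegative coefficients, which we call its *degrees*.

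Let $H_i$ be the normal subgroup spanned by the $X_a$ of positive $i$th degree. Let $L_i$ be the subgroup spanned by the other $X_a$. Then $G=H_i\rtimes L_i$, and $\delta_{ke_i}$ fixes $L_i$ pointwise.

A kernel is *$i$-cancellative* if its image in $G/H_i$ is zero. Such kernels form a two-sided convolution ideal, which is stable under dilation and inversion and contains the generators of color $i$. A kernel is *$I$-cancellative* if this holds for all $i\in I$, and *cancellative* if it holds for all $i$.

Every admissible $\psi$ is cancellative. Indeed, as $t_i\to-\infty$, the function $A_t^\psi f$ converges in $L^2$ to the average defined by the image of $\psi$ in $L_i$. Finiteness of $\int\|A_t^\psi f\|_2^2\,dt$ for all $f$ forces this image to vanish.

### 4.1. Two factorizations

**Lemma 4.1 (Splitting off one color).** *Let $I\ne\emptyset$, and let $\psi\in\mathcal B_{N_1}(K)$ be $I$-cancellative.*

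*(i) The kernel $\psi$ is a finite sum of terms $\eta*W$, where $\eta\in C_c^\infty(G)$ and $W$ is a word in the generators containing every color in $I$. The same holds with $W*\eta$.*

*(ii) Given $N$, if $N_1$ is large then $\psi=\sum_m\eta_m*\zeta_m$, with uniformly bounded supports and $\sum\|\eta_m\|_{C^N}\|\zeta_m\|_{C^N}\lesssim1$. Here, for some $i=i(m)\in I$, $\eta_m$ is a smooth density on $H_i$ with integral zero, and $\zeta_m$ is an $(I\setminus\{i\})$-cancellative smooth density on $L_i$.*

*Proof.* Fix $\theta\in C_c^\infty(\mathbb R)$ with integral one, and put $E_a\psi=\theta(x_a)\int\psi\,dx_a$. Expand
$$\psi=\sum_J\prod_{a\in J}(1-E_a)\prod_{a\notin J}E_a\,\psi.\tag{4.1}$$
A term vanishes unless $J$ contains a coordinate of $H_i$ for every $i\in I$. Each surviving term has the form $(\prod_{a\in J}\partial_a)\eta$ with $\eta\in C_c^\infty$.

We can write $\partial_a\eta=\sum_bX_b(p_{ab}\eta)$, where $p_{ab}$ is a polynomial of weight $\lambda_b-\lambda_a$. So passing to left-invariant derivatives lowers no degree. Expanding those derivatives into words in the generators preserves degrees. In product type, a word of positive $i$th degree must contain the color $i$. This proves (i), with control of supports and norms. The second form follows by inversion.

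For (ii), read $W$ from the right until every color in $I$ has appeared, and let $i$ be the last color to appear. Then $\eta*W=\eta'*W'$, where $\eta'$ is $i$-cancellative and $W'$ contains every color in $I\setminus\{i\}$ but no letter of color $i$.

Expand $\eta'(hl)$ in a Fourier series in $l\in L_i$, multiplied by a fixed cutoff. This gives $\eta'=\sum\eta_m*\zeta_m'$ with $\int\eta_m=0$ and decay of any prescribed order. Put $\zeta_m=\zeta_m'*W'$. ∎

Write $\Delta_i\phi=\phi-\phi_{e_i}$. This kernel is $i$-cancellative.

**Lemma 4.2 (A reproducing pair).** *There are $\Phi\in C_c^\infty(G)$ of integral one and finitely many cancellative $\tilde\psi_l,\psi_l\in C_c^\infty(G)$ such that*
$$\Delta_1\cdots\Delta_r\Phi=\sum_l\tilde\psi_l*\psi_l.$$

*Proof.* Choose $\theta$ in (4.1) with vanishing moments of orders $1,\dots,q$. Put $\phi=\prod_a\theta(x_a)$ and $\Phi=\phi*\phi$. By the product rule for differences, $\Delta_1\cdots\Delta_r\Phi$ is a sum of terms $\alpha*\beta$. Here $\alpha$ and $\beta$ are dilates of $(\prod_{i\in I}\Delta_i)\phi$ and $(\prod_{i\notin I}\Delta_i)\phi$ for some set $I$.

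The operator $1-E_a$ sends a dilate of $\theta$ to a $q$th derivative of a test function. Hence (4.1) writes $\alpha*\beta$ as a sum of terms $\eta*D*\eta'$, where $D$ is a monomial in the $X_a$ with all degrees at least $cq$.

For large $q$, the factors of such a monomial can be divided into two groups, each of positive degree in every color. Reordering the factors accordingly creates only shorter monomials with the same degrees. Induction on the length gives $D=\sum D'*D''$ with $D'$ and $D''$ cancellative. Use the kernels $\eta*D'$ and $D''*\eta'$. ∎

Inequalities between elements of $\mathbb Z^r$ are understood coordinatewise. Telescoping gives
$$A_t^\Phi f=\sum_l\sum_{s\ge t}A_s^{\tilde\psi_l}A_s^{\psi_l}f,\qquad t\in\mathbb Z^r.\tag{4.2}$$
Such series converge absolutely at every point, since $|A_s^\psi f|\lesssim(\det\delta_s)^{-1/2}\|f\|_2$.

### 4.2. Almost orthogonality and truncated sums

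Say that a smooth kernel has *size* $n\ge1$ if it is supported in $\delta_{nv}B$ and has $C^1$ norm at most $e^n$.

Let $G_i$ be the subgroup generated by the color $i$. Fix a symmetric, smooth, compactly supported probability density on $G_i$, and let $P_k^i$ be the associated average at scale $ke_i$. These operators are self-adjoint, and $f\mapsto\sup_k|P_k^if|$ is bounded on $L^2$. Put
$$R_m^i=P_m^i-1_{m\le0}\,\mathrm{Id}.$$
The next proof follows the iterated convolution method of [RS1, Ch]. Unmarked norms are operator norms on $L^2$.

**Lemma 4.3 (Almost orthogonality).** *If $\kappa,\kappa'$ are cancellative and of size $n$, then*
$$\|R_m^iA^\kappa\|\le e^{Cn-c|m|},\qquad\|(A_s^\kappa)^*A_{s'}^{\kappa'}\|\le e^{Cn-c|s-s'|}.$$

*Proof.* For $m\le0$, the first bound follows from the mean value theorem. For $m>0$, conjugation by $\delta_{nv}$ reduces it to proving $\|P_m^iA^\kappa\|\lesssim e^{-cm}$ for $\kappa\in\mathcal B_1(B)$ and large $m$. A further dilation turns this operator into $T=P_0^iA^\kappa_{-me_i}$.

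The kernel of $(TT^*)^qT$ has the form $\nu*\kappa_{-me_i}$. In each copy of $\kappa$ occurring in $\nu$, use the coordinates $hl\in H_iL_i$ and fix $h$. What remains is the image of a $C_c^1$ density under a polynomial map. As $m\to\infty$, these maps converge uniformly in the fixed variables to an alternating product of elements of $G_i$ and $L_i$.

These two subgroups generate $G$, so the limit map has full rank somewhere if $q$ is large. Thus, for large $m$, some maximal Jacobian minor $\mathcal J$ is a polynomial whose coefficients are bounded and not all small. On the support of the density, $|\{|\mathcal J|\le2\rho\}|\lesssim\rho^c$. Remove this set by a smooth cutoff and integrate by parts on the rest, using Cramer's rule. For small $y$ we get, in total variation,
$$\|\nu*[y]-\nu\|\lesssim\rho^c+\rho^{-2}|y|.$$
Take $\rho=|y|^{1/3}$. The $i$-cancellation of $\kappa$ now gives $\|\nu*\kappa_{-me_i}\|_1\lesssim e^{-c'm}$. Since $\|T\|^{2q+1}=\|(TT^*)^qT\|$, the first bound follows.

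For the second, choose $i$ maximizing $|s_i-s_i'|$. Insert $P_k^i+(\mathrm{Id}-P_k^i)$ between the two operators, with $k$ halfway between $s_i$ and $s'_i$. ∎

**Lemma 4.4 (Truncated sums).** *Let $\kappa$ be cancellative and of size $n$, and suppose $\|A^\kappa\|\le\gamma$ with $\gamma\ge e^{-n}$. For every $I\subset\{1,\dots,r\}$ and every finitely supported family $(F_s)_{s\in\mathbb Z^r}$,*
$$\Big\|\sup_{t\in\mathbb Z^r}\Big|\sum_{s:\ s_i\ge t_i\ (i\in I)}A_s^\kappa F_s\Big|\Big\|_2\lesssim\gamma n^C\Big(\sum_s\|F_s\|_2^2\Big)^{1/2}.$$

*Proof.* For $I=\emptyset$, expand the square and use
$$\|(A_s^\kappa)^*A_{s'}^\kappa\|\le\min(\gamma^2,e^{Cn-c|s-s'|}).$$

Now let $i\in I$, and assume the result for $I\setminus\{i\}$. The kernel $\kappa^m$ of $R_m^iA^\kappa$ is cancellative and has size $C(n+|m|)$. Its operator norm is at most $2\min(\gamma,e^{Cn-c|m|})$. Keeping the other truncations implicit, we have
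$$\sum_{s_i\ge k}A_s^\kappa F_s=P_k^i\sum_sA_s^\kappa F_s-\sum_{m\in\mathbb Z}\ \sum_{s_i=k-m}A_s^{\kappa^m}F_s.$$
The first term is controlled by the maximal bound for $P_k^i$ and the induction hypothesis. In the $m$th remaining term, replace the supremum over $k$ by an $\ell^2$ sum, and apply the induction hypothesis to each family $F_s1_{s_i=k-m}$. Finally,
$$\sum_m\min(\gamma,e^{Cn-c|m|})(n+|m|)^C\lesssim\gamma n^{C+1}.\qquad∎$$

By Fatou's lemma, the fully truncated estimate extends to all square-summable families. By duality, the case $I=\emptyset$ gives $\sum_s\|A_s^\kappa f\|_2^2\lesssim\|f\|_2^2$. Thus cancellative kernels are admissible. Also, (4.2) yields the unconditionally convergent $L^2$ expansion
$$f=\sum_l\sum_{s\in\mathbb Z^r}A_s^{\tilde\psi_l}A_s^{\psi_l}f.\tag{4.3}$$
Conjugation by a dilation transfers every estimate on $\mathbb Z^r$ to any translate of this lattice.

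**Lemma 4.5 (A mixed estimate).** *If $\psi\in\mathcal B_1(K)$ is $i$-cancellative, then*
$$\sum_{k\in\mathbb Z}\Big\|\sup_{t\in\mathbb Z^r,\ t_i=k}|A_t^\psi f|\Big\|_2^2\lesssim\|f\|_2^2.$$

*Proof.* The kernel $\kappa=(\prod_{j\ne i}\Delta_j)\psi$ is cancellative, and $A_t^\psi f=\sum_{s\ge t,\ s_i=t_i}A_s^\kappa f$. By (4.3),
$$A_s^\kappa f=\sum_l\sum_{m\in\mathbb Z^r}A_s^{\kappa*(\tilde\psi_l)_m}A_{s+m}^{\psi_l}f.$$
The kernel $\kappa*(\tilde\psi_l)_m$ has size $C(1+|m|)$. By Lemma 4.3, its operator norm is $O(e^{-c|m|})$. Apply Lemma 4.4 to $F_s=1_{s_i=k}A_{s+m}^{\psi_l}f$. Take the $\ell^2$ sum over $k$, and then sum over $m$ and $l$. ∎

## 5. The area theorem in product type

We prove a localized estimate by induction on the number of cancellations. One statement serves both as a distributional inequality and as a Carleson measure estimate, and the latter form closes the induction.

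### 5.1. Removing one parameter at a time

Let $\mathbb Z^I$ be the lattice generated by the $e_i$, $i\in I$.

**Proposition 5.1 (The localized multi-parameter estimate).** *For each $I\subset\{1,\dots,r\}$ there are a ball $B_I$ and $\epsilon_I>0$ with the following property. For measurable $E$, put*
$$E_t^I=\{x:\ |\{y\in B_I:x\delta_ty\notin E\}|\le\epsilon_I\}.$$
*For each compact $K$ there is $N$ such that*
$$\sum_{t\in t^0+\mathbb Z^I}\int_{E_t^I}|A_t^\psi f|^2\lesssim_K\int_E(\mathcal Mf)^2+\min(|E|,|E^c|)\tag{5.1}$$
*whenever $\psi\in\mathcal B_N(K)$ is $I$-cancellative, $t^0\in\mathbb R^r$, $f\in L^2$ and $E\subset\{\mathcal Mf\le1\}$.*

*Proof.* For $I=\emptyset$, take $B_I=B$ and $\epsilon_I=|B|/2$. On $E_t^I$ we have
$$|A_t^\psi f(x)|^2\lesssim\int_B(1_E\mathcal Mf)^2(x\delta_ty)\,dy,$$
and integration gives (5.1).

Let $I\ne\emptyset$, and assume the result for its proper subsets. By Lemma 4.1(ii), it suffices to treat $\psi=\eta*\zeta$ associated with one $i\in I$, where the two factors have bounded derivatives up to a high order. Put $J=I\setminus\{i\}$.

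Take $\varphi$ on $H_i$ as in Subsection 2.2, and a smooth, compactly supported probability density $\theta$ on $L_i$, such that $\varphi*\theta$ is positive on the closure of $B_J$. Put $V_t=A_t^{\varphi*\theta}1_{E^c}$. Choose $\epsilon$ small, then $B_I$ large and $\epsilon_I$ small, so that for every $i\in I$,
$$E_t^I\subset\{V_t\le\epsilon\},\qquad\{V_t\le3\epsilon\}\subset E_t^J.$$
None of these choices depends on $K$.

Write $t=t'+ke_i$ with $t'\in t^0+\mathbb Z^J$. The functions $A_t^\zeta f$ and $A_t^\theta1_{E^c}$ do not depend on $k$. Apply Lemma 2.4 to them on each coset of $H_i$, parametrized by $h\mapsto x\delta_{t'}h$. Integrate over the cosets and sum in $t'$. By Fatou's lemma, the left side of (5.1) is at most a constant times
$$\sup_k\sum_{t'}\int_{E_t^J}|A_t^{\varphi*\zeta}f|^2+\sum_k\sum_{t'}\int_{E_t^J}(F_t^*\sigma_t)^2.\tag{5.2}$$
Here $F_t^*=\sup_{\eta'}|A_t^{\eta'*\zeta}f|$ and $\sigma_t=\sup_{\int\eta'=0}|A_t^{\eta'*\theta}1_{E^c}|$. The kernels $\eta'$ on $H_i$ have fixed compact support and bounded derivatives up to an order that we may choose.

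The kernels $\varphi*\zeta$ and $\eta'*\zeta$ are $J$-cancellative. So the induction hypothesis bounds the first term of (5.2). Together with Remark 2.3, it also gives, for each fixed $k$ and each measurable $U$,
$$\sum_{t'}\int_{(E\cap U)_t^J}(F_t^*)^2\lesssim|U|.\tag{5.3}$$

Let $g$ be the indicator of whichever of $E$ and $E^c$ has smaller measure. Replacing $1_{E^c}$ by $g$ does not change $\sigma_t$. The kernels defining $\sigma_t$ are $i$-cancellative, and so are their translates. Lemma 4.5 and Remark 2.3 therefore provide functions $h_k$ such that
$$\sum_k\|h_k\|_2^2\lesssim\|g\|_2^2,\qquad\sigma_t(x)\le h_k(x\delta_ty)\quad(y\in B_J).$$
If $x\in E_t^J$ and $\sigma_t(x)>\rho$, then $x\in(E\cap\{h_k>\rho\})_t^J$. By (5.3), the second term of (5.2) is at most
$$C\sum_k\int_0^\infty\rho\,|\{h_k>\rho\}|\,d\rho\lesssim\min(|E|,|E^c|).\qquad∎$$

### 5.2. Completion of the sufficiency proof

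Let $0<p<2$. For large $N$, define
$$\mathcal Sf=\Big(\int_{\mathbb R^r}\sup_\psi|A_t^\psi f|^2\,dt\Big)^{1/2},$$
where the supremum is over cancellative $\psi\in\mathcal B_N(B)$. Then $S_\psi f\lesssim\mathcal Sf$ for every admissible $\psi$.

Apply Proposition 5.1 with all the colors and $E=\{\mathcal Mf\le1\}$. The set $\{M1_{E^c}\le c\}$ is contained in every $E_t^I$, and its complement has measure $O(|E^c|)$. Use Remark 2.3, integrate over $t^0\in[0,1]^r$, and rescale $f$. This gives
$$|\{\mathcal Sf>\lambda\}|\lesssim\lambda^{-2}\int\min(\mathcal Mf,\lambda)^2.$$
Integration against $\lambda^{p-1}d\lambda$ and Lemma 2.2 yield
$$\|\mathcal Sf\|_p\lesssim\|\mathcal Mf\|_p\lesssim\|M_\phi f\|_p.\tag{5.4}$$
This proves (1.1).

For the converse, put
$$S^\circ f(x)^2=\sum_l\sum_{s\in\mathbb Z^r}\int_B|A_s^{\psi_l}f(x\delta_sy)|^2\,dy,\qquad\Omega=\{S^\circ f>\lambda\}.$$
Let $F_{l,s}(z)$ equal $A_s^{\psi_l}f(z)$ if at least half of $z\delta_sB$ lies outside $\Omega$, and zero otherwise. By Fubini's theorem,
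$$\sum_{l,s}\|F_{l,s}\|_2^2\lesssim\int_{\Omega^c}(S^\circ f)^2.$$
If $M1_\Omega(x)\le c$, then (4.2) gives $A_t^\Phi f(x)=\sum_l\sum_{s\ge t}A_s^{\tilde\psi_l}F_{l,s}(x)$ for all $t\in\mathbb Z^r$. Lemma 4.4 therefore implies
$$|\{M_\Phi^\circ f>\lambda\}|\lesssim|\Omega|+\lambda^{-2}\int_{\Omega^c}(S^\circ f)^2.$$
Integrating and using Lemma 2.2, we obtain
$$\|\mathcal Mf\|_p\lesssim\|S^\circ f\|_p.\tag{5.5}$$
Average the $p$th power of (5.5) over the translates of $\mathbb Z^r$ and apply Hölder's inequality. This proves (1.2) and completes the proofs of Theorem 1.1 and Corollary 1.2. ∎

## 6. Poisson integrals on symmetric spaces

The Poisson kernel decays slowly. We first show that translating a kernel costs only a power of a logarithm, and then deduce Theorem 1.3 from (5.4) and (5.5).

### 6.1. The kernel and its translates

We use the following three known facts.

**(P1)** For $D\in\mathcal U(\mathfrak g)$ and $(w,s)$ in a compact subset of $G\times\mathbb R^r$, we have $|[w]*(D*P)_s|\lesssim P$.

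**(P2)** We have $\int_{|y|>R}P\lesssim R^{-c}$ for some $c>0$.

**(P3)** Every $\eta\in C_c^\infty(G)$ can be written as
$$\eta=\iint h(z,s)\,[z]*P_s\,dz\,ds,\qquad|h(z,s)|\lesssim_q(1+|z|)^{-q}e^{-q|s|}\quad\text{for all }q.$$

Here $P$ is the $\mathbf K$-invariant probability density on the compact Furstenberg boundary, written in the chart $G$. Its smoothness and positivity give (P1). Fact (P2) follows from Harish-Chandra's estimates $P^{3/4}\in L^1$ and $P\lesssim(1+|y|)^{-c}$; see [KW].

For (P3), the Poisson transform is injective on distributions [He]. So $P$ generates the Harish-Chandra module of the representation of $\mathbf G$ on smooth densities on the boundary. By the Casselman–Wallach theorem [BK], every smooth density is then obtained from $P$ by the action of a rapidly decreasing function on $\mathbf G$. Integrating that function over $\mathbf K$ gives (P3).

Logarithmic bounds for translated maximal operators are also the tool behind [Sj].

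**Lemma 6.1 (Logarithmic cost of translation).** *For $F(x,t)$ continuous in $x$, with $t$ in a translate of $\mathbb Z^r$,*
$$\big\|\sup_t|F(x\delta_ty,t)|\big\|_1\lesssim\log^C(2+|y|)\,\big\|\sup_{t,\ w\in B}|F(x\delta_tw,t)|\big\|_1,$$
$$\Big\|\Big(\sum_t|F(x\delta_ty,t)|^2\Big)^{1/2}\Big\|_1\lesssim\log^C(2+|y|)\,\Big\|\Big(\sum_t\int_B|F(x\delta_tw,t)|^2dw\Big)^{1/2}\Big\|_1.$$

*Proof.* Put $M^yf(x)=\sup_t|B|^{-1}\int_{yB}|f(x\delta_tw)|\,dw$. In coordinates of the second kind, cover $yB$ by grid cubes of side $c(2+|y|)^{-C}$ and total measure $O(1)$.

The weights are integral. So the maximal operator of each cube is dominated by a composition of one-dimensional lacunary maximal operators over shifted intervals. A shift by $R$ interval lengths gives $L^2$ norm $O(\log(2+R))$ [St, Chapter II]. Hence $\|M^y\|\lesssim\log^C(2+|y|)$.

In either estimate, let $\Omega$ be the set where the function on the right exceeds $\lambda$, and put $\Omega^*=\{M^y1_\Omega>1/2\}$. In the first estimate, the function on the left is at most $\lambda$ outside $\Omega^*$. In the second, Fubini's theorem bounds the integral of its square outside $\Omega^*$ by $C$ times the integral over $\Omega^c$ of the square of the function on the right. Apply Chebyshev's inequality and integrate in $\lambda$. ∎

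### 6.2. Completion of the proof of Theorem 1.3

**Lower bounds.** Fact (P3) with $\eta=\Phi$ gives
$$|A_t^\Phi f(x)|\le\iint|h(z,s)|\,|u(x\delta_tz,t+s)|\,dz\,ds.$$
Lemmas 6.1 and 2.2 imply $\|\mathcal Mf\|_1\lesssim\|\mathcal Nu\|_1$.

For the area integral, note that $u_W(\cdot,t)=A_t^{W*P}f$. Write $\psi_l=\sum W*\eta_W$ by Lemma 4.1(i), and apply (P3) to each $\eta_W$. We have $W*[z]=[z]*\operatorname{Ad}(z^{-1})W$. The last factor is a combination of finitely many words containing every color, with coefficients polynomial in $z$. So, for large $\ell$ and all $w\in B$,
$$|A_t^{\psi_l}f(x\delta_tw)|\le\sum_W\iint\tilde h(z,s)\,|u_W(x\delta_tz,t+s)|\,dz\,ds,$$
where $\tilde h$ decays as in (P3). Apply Minkowski's inequality and Lemma 6.1, and then Cauchy–Schwarz in $s$ modulo $\mathbb Z^r$. This gives $\|S^\circ f\|_1\lesssim\|\mathcal Au\|_1$. By (5.5), $\|\mathcal Mf\|_1\lesssim\|\mathcal Au\|_1$.

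**Upper bounds.** Write $P=\sum_{n\ge1}\theta^nP$, using a smooth partition of unity adapted to the sets $\delta_{nv}B$. Fix a word $W$; it is empty when we estimate $\mathcal Nu$. Let $\mathcal K_n$ consist of the kernels
$$\kappa=[w]*(W*(\theta^nP))_s,\qquad w\in\delta_vB,\quad s\in[0,1]^r.$$
They have size $Cn$, and each fixed derivative is $O(e^{Cn})$. They are cancellative when $W$ contains every color. By (P1) and (P2), the function $k_n=\sup_{\mathcal K_n}|\kappa|$ satisfies $\|k_n\|_1\lesssim e^{-cn}$.

Put $F_t=\sup_{\mathcal K_n}|A_t^\kappa f|$ for $t\in\mathbb Z^r$. It suffices to bound $\|\sup_tF_t\|_1$ when $W$ is empty, and $\|(\sum_tF_t^2)^{1/2}\|_1$ otherwise, by $Cn^Ce^{-cn}\|\mathcal Mf\|_1$.

Let $L=C_1n$, where $C_1$ is a large integer. After a dilation along $v$, the kernel $\kappa-\kappa*\Phi_{-Lv}$ lies in $Ce^{-n}\mathcal B_N(B)$. It is cancellative whenever $\kappa$ is. So it contributes at most $Ce^{-n}\mathcal Mf$ or $Ce^{-n}\mathcal Sf$, respectively.

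For the remaining part of the maximal function, use
$$|A_t^\kappa A_{t-Lv}^\Phi f(x)|\le\int k_n(y)\,|A_{t-Lv}^\Phi f(x\delta_ty)|\,dy.$$
Lemma 6.1 gives the required bound.

For the area integral, (4.2) gives
$$|A_t^\kappa A_{t-Lv}^\Phi f(x)|\le\sum_l\sum_{s\ge-Lv}\int k_{n,s}(y)\,|A_{t+s}^{\psi_l}f(x\delta_ty)|\,dy,$$
where $k_{n,s}=\sup_{\kappa,l}|\kappa*(\tilde\psi_l)_s|$. Let $s_i$ be the largest coordinate of $s$. If $h\in H_i$ and $|h|\le e^{Cn}$, then $|\delta_{-s}h|\le e^{CL-cs_i}$. The $i$-cancellation of $\kappa$ and the smoothness of $\tilde\psi_l$ therefore give
$$\|k_{n,s}\|_1\lesssim e^{-cn}\min(1,e^{CL-cs_i}).$$
On the support of $k_{n,s}$, we have $\log(2+|\delta_{-s}y|)\lesssim L+|s|$. By Lemma 6.1, the total contribution is at most a constant times
$$e^{-cn}\sum_{s\ge-Lv}\min\big(1,e^{CL-c\max_is_i}\big)(L+|s|)^C\,\|S^\circ f\|_1\lesssim n^{C'}e^{-cn}\|S^\circ f\|_1.$$
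Since $S^\circ f\lesssim\mathcal Sf$, summing over $n$ and applying (5.4) gives
$$\|\mathcal Nu\|_1+\|\mathcal Au\|_1\lesssim\|\mathcal Mf\|_1\sim\|M_\phi f\|_1 .\qquad∎$$

## References

[BK] J. Bernstein, B. Krötz, *Smooth Fréchet globalizations of Harish-Chandra modules*, Israel J. Math. 199 (2014).

[Br] J. Brossard, *Comparaison des "normes" $L_p$ du processus croissant et de la variable maximale pour les martingales régulières à deux indices*, Ann. Probab. 8 (1980).

[CFLY] M. Cowling, Z. Fan, J. Li, L. Yan, *Characterizations of product Hardy spaces on stratified groups by singular integrals and maximal functions*, preprint (2022).

[Ch] M. Christ, *The strong maximal function on a nilpotent group*, Trans. Amer. Math. Soc. 331 (1992).

[FoS] G. B. Folland, E. M. Stein, *Hardy Spaces on Homogeneous Groups*, Princeton, 1982.

[FP] R. Fefferman, J. Pipher, *Multiparameter operators and sharp weighted inequalities*, Amer. J. Math. 119 (1997).

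[FS] C. Fefferman, E. M. Stein, *$H^p$ spaces of several variables*, Acta Math. 129 (1972).

[GS] R. F. Gundy, E. M. Stein, *$H^p$ theory for the poly-disc*, Proc. Nat. Acad. Sci. USA 76 (1979).

[He] S. Helgason, *Geometric Analysis on Symmetric Spaces*, Amer. Math. Soc., 1994.

[HL] Y. Han, G. Lu, *Some recent works on multiparameter Hardy space theory and discrete Littlewood–Paley analysis*, in Trends in Partial Differential Equations, 2010.

[HLLW] Y. Han, M.-Y. Lee, J. Li, B. D. Wick, *Maximal functions, Littlewood–Paley theory, Riesz transforms and atomic decomposition in the multi-parameter flag setting*, Mem. Amer. Math. Soc. 279 (2022).

[KP] A. Korányi, R. B. Putz, *Local Fatou theorem and area theorem for symmetric spaces of rank one*, Trans. Amer. Math. Soc. 224 (1976); *An area theorem for products of symmetric spaces of rank one*, Bull. Sci. Math. 105 (1981).

[KW] A. W. Knapp, R. E. Williamson, *Poisson integrals and semisimple groups*, J. Analyse Math. 24 (1971).

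[LLWW] J. Li, C.-W. Liang, C. Wen, Q. Wu, *Maximal functions with twisted structures, distribution inequality and applications*, arXiv:2604.00345.

[M1] H. Martikainen, *A characterization of two-depth Journé packing for bi-parameter and Zygmund rectangles*, arXiv:2608.22628.

[M2] H. Martikainen, *The Zygmund conjecture and the geometry of multiparameter maximal operators*, arXiv:2609.23895.

[Me] K. G. Merryfield, *On the area integral, Carleson measures and $H^p$ in the polydisc*, Indiana Univ. Math. J. 34 (1985).

[MM] M.-P. Malliavin, P. Malliavin, *Intégrales de Lusin–Calderón pour les fonctions biharmoniques*, Bull. Sci. Math. 101 (1977).

[RS1] F. Ricci, E. M. Stein, *Harmonic analysis on nilpotent groups and singular integrals II*, J. Funct. Anal. 78 (1988).

[RS2] F. Ricci, E. M. Stein, *Multiparameter singular integrals and maximal functions*, Ann. Inst. Fourier 42 (1992).

[Ry] V. S. Rychkov, *On a theorem of Bui, Paluszyński, and Taibleson*, Proc. Steklov Inst. Math. 227 (1999).

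[Sj] P. Sjögren, *Admissible convergence of Poisson integrals in symmetric spaces*, Ann. of Math. 124 (1986).

[St] E. M. Stein, *Harmonic Analysis*, Princeton, 1993.

[ST] T. Steger, B. Trojan, *Littlewood–Paley theory for triangle buildings*, J. Geom. Anal. 28 (2018).
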